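\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\title{Tur\'an numbers of theta graphs with paths of even length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand*{\abs}[1]{\lvert #1\rvert}
\newcommand*{\spn}[1]{\langle #1\rangle}
\newcommand*{\F}{\mathbb{F}}
\DeclareMathOperator{\ex}{ex}

\begin{document}
\maketitle

\begin{abstract}
Let $\Theta_{\ell,t}$ be the union of $t$ internally disjoint paths of length $\ell$ with common ends. For even $\ell\geq 4$ and large $n$, we prove that $\ex(n,\Theta_{\ell,t})\leq\sqrt{2\ell t}\,n^{1+1/\ell}$, replacing the factor $t^{1-1/\ell}$ in a bound of Bukh and Tait by $t^{1/2}$. When $t$ grows faster than $\log n$ but slower than a small power of $n$, we determine $\ex(n,\Theta_{\ell,t})$ asymptotically.
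\end{abstract}

\section{Introduction}

The \emph{Tur\'an number} $\ex(n,F)$ is the largest number of edges that a graph on $n$ vertices can have without containing a copy of $F$. It is poorly understood for bipartite $F$, even for cycles. Bondy and Simonovits \cite{BS} proved that $\ex(n,C_{2\ell})=O(\ell n^{1+1/\ell})$. The coefficient of $n^{1+1/\ell}$ has since been lowered to $\ell-1$ by Pikhurko \cite{Pikhurko}, to $80\sqrt{\ell}\log\ell$ by Bukh and Jiang \cite{BJ}, and to $16\sqrt{5\ell\log\ell}$ by He \cite{He}.

Joining two vertices by $t$ internally disjoint paths of length $\ell$ gives the \emph{theta graph} $\Theta_{\ell,t}$; thus $\Theta_{\ell,2}=C_{2\ell}$. Faudree and Simonovits \cite{FS} extended the bound $O_{\ell,t}(n^{1+1/\ell})$ to all theta graphs, and Conlon \cite{Conlon} matched it for $t$ large in terms of $\ell$. For $\ell=2$, F\"uredi \cite{Furedi} showed that $\ex(n,\Theta_{2,t})\sim\frac12\sqrt{t-1}\,n^{3/2}$. The dependence on $t$ for general $\ell$ was studied by Bukh and Tait \cite{BT}, whose main theorem is that
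\begin{equation}\label{eq:BT}
\ex(n,\Theta_{\ell,t})=O_\ell\bigl(t^{1-1/\ell}n^{1+1/\ell}\bigr)
\end{equation}
for $n$ large in terms of $\ell$ and $t$. They showed that \eqref{eq:BT} is tight for odd $\ell$. For even $\ell$ they obtained the lower bound $\Omega_\ell(t^{1/\ell}n^{1+1/\ell})$, and left the tightness of \eqref{eq:BT} open.

We show that \eqref{eq:BT} is not tight for any even $\ell\geq4$. Throughout the paper, put
\[
M=t(\ell/2-1)+1,\qquad P=(t-1)M^{\ell/2-1},
\]
\[
\kappa=\max_{0\leq\alpha\leq1}\alpha^{1/2+1/\ell}(1-\alpha)^{1/2}<\tfrac12,\qquad c_\ell=\kappa\,(\ell/2-1)^{1/2-1/\ell}.
\]

\begin{theorem}\label{thm:main}
For every even $\ell\geq4$ there is an $\varepsilon>0$ such that, for all large $n$ and all $2\leq t\leq n^{\varepsilon}$,
\[
\ex(n,\Theta_{\ell,t})\leq 2P^{1/\ell}n^{1+1/\ell}\leq\sqrt{2\ell t}\;n^{1+1/\ell}.
\]
If moreover $t\to\infty$, then $\ex(n,\Theta_{\ell,t})\leq(c_\ell+o(1))\sqrt t\,n^{1+1/\ell}$.
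\end{theorem}

Taking $t=2$ gives, for even $\ell\geq4$ and large $n$,
\[
\ex(n,C_{2\ell})\leq 2(\ell-1)^{1/2-1/\ell}\,n^{1+1/\ell}.
\]
For each such $\ell$ this improves the bounds of \cite{Pikhurko,BJ,He}, and it removes the logarithm from the last two.

Once $t$ outgrows $\log n$, both the exponent of $t$ and the constant $c_\ell$ in Theorem~\ref{thm:main} are best possible.

\begin{theorem}\label{thm:growing}
Fix an even $\ell\geq4$. If $t/\log n\to\infty$ and $t\leq n^{1/\ell}$, then $\ex(n,\Theta_{\ell,t})\geq(c_\ell-o(1))\sqrt t\,n^{1+1/\ell}$. So, if also $t\leq n^\varepsilon$, then
\[
\ex(n,\Theta_{\ell,t})\sim c_\ell\sqrt t\,n^{1+1/\ell}.
\]
\end{theorem}

For fixed $t$ we do not have a matching construction, but we can improve the lower bound of \cite{BT}.

\begin{theorem}\label{thm:fixed}
Fix an even $\ell\geq4$. For $t$ large in terms of $\ell$, and $n$ large in terms of $t$,
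\[
\ex(n,\Theta_{\ell,t})=\Omega_\ell\bigl(t^{2/\ell-2/\ell^2}n^{1+1/\ell}\bigr).
\]
\end{theorem}

For example, when $\ell=4$ and $t$ is fixed, the range for the exponent of $t$ shrinks from $[1/4,3/4]$ to $[3/8,1/2]$. Whether $1/2$ is the truth for fixed $t$ remains open.

Section~\ref{sec:blowup} treats the graphs on which our proof is modelled. Section~\ref{sec:general} deduces Theorem~\ref{thm:main} from three lemmas, which are proved in Sections \ref{sec:embedding} and~\ref{sec:cycles}. Theorems \ref{thm:growing} and~\ref{thm:fixed} are proved in Sections \ref{sec:growing} and~\ref{sec:fixed}. From now on $\ell\geq4$ is even, and implicit constants may depend on~$\ell$.\medskip

\textbf{Related work.} Duplicating the vertices on one side of a bipartite graph goes back to Lazebnik, Ustimenko and Woldar \cite{LUW}. As explained in \cite{He}, this construction makes $\sqrt\ell$ the natural limit for breadth-first-search bounds on $\ex(n,C_{2\ell})$. The embedding in Lemma~\ref{lem:S}(i) is in the style of \cite{FS,BT}, and our rigid paths are a variant of the good paths of Conlon, Janzer and Lee \cite{CJL}. The main new ingredient is the parity argument in Section~\ref{sec:cycles}.

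\section{Case of blow-ups}\label{sec:blowup}

Let $H$ be bipartite with parts $A$ and $B$. Write $H(h)$ for the graph in which every vertex of $A$ is replaced by $h$ copies with the same neighbors, while $B$ is left alone. Paths of $H$ with common ends are \emph{separated} if each has an interior vertex in $B$, and no vertex of $B$ is interior to two of them.

\begin{lemma}\label{lem:blowup}
Suppose that $H$ has no cycle of length at most $\ell$, that no two vertices of $A$ are joined by $t$ separated paths of length at most $\ell$, and that no two vertices of $B$ are joined by $t/\ell$ or more such paths. If $h\leq M$, then $H(h)$ is $\Theta_{\ell,t}$-free.
\end{lemma}
\begin{proof}
Suppose $x$ and $y$ are joined by $t$ internally disjoint paths of length $\ell$ in $H(h)$. Each path projects to a walk in $H$ that spans a tree and visits no vertex of $B$ twice. Let $R$ be the path in this tree between the ends of the walk. Every vertex of $A$ on the walk lies on $R$, for otherwise its neighbor in the direction of $R$ would be visited twice.

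If $x$ and $y$ are copies of one vertex, it follows that this vertex has at least $2+t(\ell/2-1)>M$ copies, which is false. If they are copies of different vertices, the $t$ paths $R$ are separated, contrary to assumption. Finally, let $x,y\in B$. A path $R$ with no interior vertex in $B$ is $xay$, where $a$ is the unique common neighbor of $x$ and $y$, and it comes from a path using $\ell/2$ copies of $a$. So at least $t-2M/\ell\geq t/\ell$ of the paths $R$ are separated, again a contradiction.
\end{proof}

A path of length $\ell$ between two vertices of $A$ has $\ell/2-1$ interior vertices in $A$. So $t-1$ such paths in $H$ yield $P$ paths between two given vertices of $H(M)$. This is the origin of the number~$P$.

\section{General case}\label{sec:general}

\paragraph{Outline.} We show that most paths in a $\Theta_{\ell,t}$-free graph behave as they do in a blow-up. The role of copies is played by \emph{twins}, which are vertices with many common neighbors. There are two main points. First, for most paths shorter than $\ell$, the two ends determine the second vertex up to replacement by a twin. Second, for most edges, only one of the two ends can be replaced by a twin. Both points use that $\ell$ is even. Together they bound the number of typical paths between two vertices by $P$, and the theorem follows by counting walks.

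\paragraph{Maximum degree control.} We use a version of the regularization of Erd\H{o}s and Simonovits \cite{ES} that loses no constant factor.

\begin{lemma}\label{lem:reg}
A graph with $n$ vertices and $cn^{1+1/\ell}$ edges, where $c\geq1$, has a subgraph $G$ on $N\geq n^{1/(2\ell)}$ vertices with $e(G)\geq(1-o(1))cN^{1+1/\ell}$ and maximum degree at most $3(e(G)/N)\log N$.
\end{lemma}
\begin{proof}
Put $\beta=1/(2\ell)$. Choose a subgraph, with $N$ vertices and $E$ edges, that maximizes $E/N^{1+\beta}$. Then $N^2\geq E\geq cn^\beta N^{1+\beta}$, so $N\geq n^\beta$ and $E\geq cN^{1+1/\ell}$. Let $X$ consist of its $s=\lceil N/\log N\rceil$ vertices of highest degree. Split the other vertices into at most $\log N$ sets of size at most $s$. By maximality, $X$ together with one of these sets spans at most $E(2s/N)^{1+\beta}$ edges. Hence only $o(E)$ edges meet $X$. After they are deleted, all degrees are at most $2E/s$.
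\end{proof}

We may therefore assume that $G$ is a $\Theta_{\ell,t}$-free graph with $n$ vertices, $dn$ edges and maximum degree $\Delta$, where
\[
d\geq n^{1/\ell}/2,\qquad \Delta\leq3d\log n,\qquad t\leq n^{2\ell\varepsilon}.
\]
We shall prove that $d\leq(4\kappa+o(1))(Pn)^{1/\ell}$, and that $d\leq(\kappa+o(1))(Pn)^{1/\ell}$ if $t\to\infty$. This gives Theorem~\ref{thm:main}, because $4\kappa<2$, $P\leq(\ell t/2)^{\ell/2}$, and $\kappa P^{1/\ell}\sim c_\ell\sqrt t$ as $t\to\infty$.

Write $X\lesssim Y$ for $X\leq(t\log n)^{O(1)}Y$. We take $\varepsilon$ so small that every quantity below that is $\lesssim n\Delta^{\ell-1/2}$ is $o(nd^\ell)$.

\paragraph{Twins and rigid paths.} Put $K=t^3\log n$.

\begin{definition}
For $2\leq m\leq\ell$, distinct vertices $x,y$ are \emph{$m$-linked} if, for every set $Z$ of at most $K$ vertices, some path of length $m$ from $x$ to $y$ has no interior vertex in $Z$. Vertices that are $2$-linked are \emph{twins}. A path of length at most $\ell$ is \emph{rigid} if for no $m\geq2$ does it have a subpath of length $m$ with $m$-linked ends. A \emph{lens of length $j$}, where $2\leq j<\ell$, is an ordered pair of internally disjoint rigid paths $u_0\dotsm u_j$ and $u'_0\dotsm u'_j$ with $u_0=u'_0$ and $u_j=u'_j$.
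\end{definition}

Twins are exactly the pairs with more than $K$ common neighbors. No pair is $\ell$-linked, since otherwise we could find $\Theta_{\ell,t}$ greedily.

\begin{lemma}[Proved in Section~\ref{sec:embedding}]\label{lem:rigid}
Any two vertices are joined by $\lesssim1$ rigid paths. For $2\leq m\leq\ell$, the number of walks of length $m$ that are not rigid paths is $\lesssim n\Delta^{m-1}$.
\end{lemma}

\begin{lemma}[Proved in Section~\ref{sec:embedding}]\label{lem:orient}
There is an oriented spanning subgraph $G'$ of $G$ with $(1-o(1))dn$ edges such that the following holds whenever $x$ and $a$ are adjacent in $G'$. At most $M-1$ twins of $a$ are adjacent to $x$ in $G'$, and none is if the edge is directed from $x$ to~$a$.
\end{lemma}

\begin{lemma}[Proved in Section~\ref{sec:cycles}]\label{lem:key}
The number of lenses of length $j$ in which $u_1$ and $u'_1$ are not twins is $\lesssim n\Delta^{j-1/2}$.
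\end{lemma}

\paragraph{Good paths.} A rigid path $w_0\dotsm w_j$ with $2\leq j<\ell$ is \emph{forked} if there is a rigid path $w'_0\dotsm w'_j$ from $w_0$ to $w_j$ such that $w'_1$ is neither $w_1$ nor a twin of $w_1$. A rigid path is \emph{good} if none of its subpaths, read in either direction, is forked. Paths in $G'$ may traverse edges forward or backward, and the sequence of these directions is the \emph{pattern} of the path.

\begin{lemma}\label{lem:good}
\begin{enumerate}[label=(\alph*)]
\item All but $o(nd^\ell)$ walks of length $\ell$ in $G$ are good paths whose ends are not joined by a shorter walk.
\item Let $1\leq j<\ell$. The good paths of length $j$ in $G'$ with given ends and a given pattern number at most $M^r$, where $r$ is the number of backward edges among the first $j-1$. If the first edge is forward, they all have the same second vertex.
\end{enumerate}
\end{lemma}
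\begin{proof}
(a) By Lemma~\ref{lem:rigid}, the number of rigid paths of length $j$ whose ends are joined by a shorter walk is $\lesssim n\Delta^{j-1}$. Let $w$ be any other forked path of length $j$, with witness $w'$. Let $w'_b=w_a$ be the first vertex of $w'$ after $w_0$ that lies on $w$. Then $a=b$, as there is no shorter walk. The initial segments of length $a$ form a lens counted in Lemma~\ref{lem:key}. So there are $\lesssim n\Delta^{a-1/2}\Delta^{j-a}=n\Delta^{j-1/2}$ forked paths of length $j$. Hence $\lesssim n\Delta^{\ell-1/2}$ walks of length $\ell$ contain a forked path, and Lemma~\ref{lem:rigid} bounds the non-rigid walks.

(b) The second vertices of any two of these paths are equal or are twins. By Lemma~\ref{lem:orient} there are at most $M$ possible second vertices, and at most one if the first edge is forward. Now use induction on~$j$.
\end{proof}

\paragraph{Counting walks.} In a bipartite graph with parts $A,B$ and $e$ edges, the number of walks of length $2k$ that start in $A$ is at least
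\begin{equation}\label{eq:walks}
\abs A\left(\frac{e^2}{\abs A\abs B}\right)^{k}.
\end{equation}
For $k=1$ this is the Cauchy--Schwarz inequality. The general case follows by convexity, applied to the eigenvalues of $WW^{T}$, where $W$ is the $A\times B$ adjacency matrix.

Take any partition $V(G)=A\cup B$, and let $e_{AB}$ be the number of edges of $G'$ directed from $A$ to $B$. Fix $x,y\in A$ not joined by a walk of length less than $\ell$, and consider the good paths of length $\ell$ from $x$ to $y$ made of these edges. If two of them share an interior vertex, they visit it at the same step. Lemma~\ref{lem:good}(b), applied to their initial segments, then shows that they have the same second vertex. So paths with different second vertices are internally disjoint, and at most $t-1$ second vertices occur. By Lemma~\ref{lem:good}(b) again, each second vertex lies on at most $M^{\ell/2-1}$ of the paths. Thus there are at most $P$ paths in all.

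Now \eqref{eq:walks} and Lemma~\ref{lem:good}(a) give
\[
e_{AB}^\ell\leq\abs A^{\ell/2-1}\abs B^{\ell/2}\bigl(\abs A^2P+o(nd^\ell)\bigr),
\]
and therefore
\begin{equation}\label{eq:AB}
e_{AB}\leq\kappa P^{1/\ell}n^{1+1/\ell}+o(dn).
\end{equation}
For a random partition the expectation of $e_{AB}$ is $e(G')/4$. Hence $d\leq(4\kappa+o(1))(Pn)^{1/\ell}$.

\paragraph{Large $t$.} Suppose that $t\to\infty$. We may assume that $d\geq\frac12c_\ell\sqrt t\,n^{1/\ell}$. Fix $\delta>0$, and let $X$ be the set of vertices whose in-degree and out-degree in $G'$ are both at least $\delta d$. We claim that fewer than $\delta dn$ edges have their tail in $X$.

Suppose not. Apply \eqref{eq:walks} to these edges, viewed as a bipartite graph between $X$ and a copy of $V(G)$. We obtain at least $n(\delta d)^{\ell-2}$ walks $w_1\dotsm w_{\ell-1}$ in which every odd-indexed vertex is in $X$ and is the tail of its edges. Adding edges $w_0\to w_1$ and $w_\ell\to w_{\ell-1}$ gives at least $n(\delta d)^\ell$ walks, and at least half of them are good paths.

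For given $w_0$ and $w_\ell$, the interior vertices of a maximal family of internally disjoint paths of length $\ell$ form a set of size less than $\ell t$ that meets every such path. Specify a vertex $w_i$ in this set, together with its index $i$. Apply Lemma~\ref{lem:good}(b) to $w_0\dotsm w_i$ and to $w_\ell\dotsm w_i$. Only the vertices $w_3,w_5,\dotsc,w_{\ell-3}$ can contribute a factor of $M$. Hence
\[
\tfrac12n(\delta d)^\ell\leq n^2\ell^2tM^{\ell/2-2}=O(n^2t^{\ell/2-1}),
\]
which is false for large $t$. The claim follows.

Let $A$ be the set of vertices of in-degree less than $\delta d$, and let $B$ be its complement. An edge not directed from $A$ to $B$ has its head in $A$, or its tail in $X$, or a tail of out-degree less than $\delta d$. So $e_{AB}\geq e(G')-3\delta dn$. As $\delta$ is arbitrary, \eqref{eq:AB} yields $d\leq(\kappa+o(1))(Pn)^{1/\ell}$. This proves Theorem~\ref{thm:main}, given the three lemmas.

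\section{Embedding \texorpdfstring{$\Theta_{\ell,t}$}{theta graphs}}\label{sec:embedding}

Put $L=\ell t$, and note that $\Theta_{\ell,t}$ has at most $L$ vertices. The next lemma says that a linked pair cannot be moved around freely, whether we move one of its vertices or both.

\begin{lemma}\label{lem:S}
There are sets $S(x,y)=S(y,x)\subset V(G)$ of size $O(t)$, defined for distinct $x,y$, with the following properties. Let $x,y$ be $m$-linked, where $2\leq m<\ell$.
\begin{enumerate}[label=(\roman*)]
\item If $yz$ is an edge and $z\neq x$, then $z\in S(x,y)$ or $y\in S(x,z)$.
\item If $m$ is even, $xx'$ and $yy'$ are edges, and $x'\neq y'$, then $S(x,y)$ meets $\{x',y'\}$ or $S(x',y')$ meets $\{x,y\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (ii), fix an even $m$ and define a bipartite graph $\Gamma$. Its left nodes are the ordered $m$-linked pairs, and its right nodes are copies of all ordered pairs of distinct vertices. Join $(x,y)$ to $(x',y')$ if $xx'$ and $yy'$ are edges of $G$.

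We claim that every non-empty induced subgraph $\Gamma'$ has a node whose neighbors in $\Gamma'$ all meet some set of at most $L$ vertices of $G$. Otherwise, from each node of $\Gamma'$ we can step to a neighbor that avoids any $L$ prescribed vertices. Put $r=(\ell-m)/2$. Start at a node $(x,y)$ of $\Gamma'$, on the left if $r$ is even and on the right if $r$ is odd. Grow $t$ walks of length $r$ from it, always stepping to a pair of unused vertices. Each walk gives two paths of length $r$ in $G$, one from $x$ and one from $y$, whose other ends are $m$-linked. Join these ends by paths of length $m$ with unused interior vertices. The result is a $\Theta_{\ell,t}$, which proves the claim.

Removing nodes one at a time, we can now order the nodes of $\Gamma$ and give each a set of at most $L$ vertices that meets all its later neighbors. Every edge of $\Gamma$ is then taken care of by its earlier end.

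For (i), fix $m$ and $x$. Let the left nodes be the vertices $m$-linked to $x$, let the right nodes be copies of the vertices other than $x$, and join nodes that are adjacent in $G$. The same claim holds. Indeed, otherwise we could grow $t$ paths of length $\ell-m$ from one node, disjoint apart from that node, avoiding $x$ and ending on the left. Joining their ends to $x$ would give a $\Theta_{\ell,t}$. Assign sets as before, and regard the node $y$ as the pair $(x,y)$.

Finally, let $S(x,y)$ be the union of the at most $8\ell$ sets assigned to $(x,y)$ or $(y,x)$.
\end{proof}

For each $m$ such that $x,y$ are not $m$-linked, choose a set $Z$ of at most $K$ vertices that witnesses this. Let $\Phi(x,y)=\Phi(y,x)$ be the union of these sets and $S(x,y)$. Then $\abs{\Phi(x,y)}\lesssim1$, and
\begin{equation}\label{eq:split}
\parbox{0.8\textwidth}{every rigid path of length at least $2$ from $x$ to $y$ has an interior vertex in $\Phi(x,y)$.}
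\end{equation}
As $n$ is large, we also have $\abs{S(x,y)}\leq K/2$.

\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
The first assertion follows from \eqref{eq:split} by induction on the length.

For the second, $O(n\Delta^{m-1})$ walks are not paths. A non-rigid path contains a minimal non-rigid subpath $x\dotsm zy$, of length $r$ say. Here $x,y$ are $r$-linked, so $r<\ell$, and $x\dotsm z$ is rigid. It suffices to show that there are $\lesssim n\Delta^{r-1}$ such subpaths.

An $r$-linked pair $x,y$ is joined by a path $x\dotsm z'y$ of length $r$ with $z'\notin S(x,y)$, and then $y\in S(x,z')$ by Lemma~\ref{lem:S}(i). So there are $\lesssim n\Delta^{r-1}$ such pairs. A minimal subpath with $z\in S(x,y)$ is determined by the pair $x,y$ up to $\lesssim1$ choices. Any other has $y\in S(x,z)$, so it is determined by its first $r-1$ edges up to $\lesssim1$ choices.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:orient}]
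If $y$ is a twin of $x$, then at least $K/2$ of their common neighbors $z$ lie outside $S(x,y)$, and $y\in S(x,z)$ for each of them. By double counting, $x$ has $O(t\deg(x)/K)$ twins. So the number of ordered pairs of twins is $\tau=O(tdn/K)$.

Fix $x$, and let $Y$ be its set of twins. Let $W$ be the set of neighbors of $x$ outside $Y$ that have at least $M$ neighbors in $Y$. We claim that $\abs W\leq L\abs Y$. Suppose not. While some $y\in Y$ has at most $L$ neighbors in $W$, delete $y$ from $Y$ and these neighbors from $W$. At the end $W$ is non-empty, each vertex of $W$ still has at least $M$ neighbors in $Y$, and each vertex of $Y$ has more than $L$ neighbors in $W$. From one vertex of $Y$, greedily grow $t$ otherwise disjoint paths of length $\ell-1$ that alternate between $Y$ and $W$. This is possible because they use $1+t(\ell/2-1)=M$ vertices of $Y$ in total. They end in $W$, so together with $x$ they form a $\Theta_{\ell,t}$. This proves the claim.

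For every $x$, delete the edges from $x$ to the original sets $Y$ and $W$. This removes at most $(L+1)\tau$ edges. In the remaining graph $G_1$, for every edge $xa$, at most $M-1$ twins of either end are adjacent to the other end.

Next consider the quadruples $(x,a,x',a')$ in which $xa$, $x'a$, $xa'$ are edges of $G_1$, the vertices $x,x'$ are twins, and $a,a'$ are twins. By Lemma~\ref{lem:S}(ii) with $m=2$, either $S(x,x')$ meets $\{a,a'\}$ or $S(a,a')$ meets $\{x,x'\}$. In the first case there are $\tau$ choices for $(x,x')$ and $O(t)$ choices for one of $a,a'$. There are then fewer than $M$ choices for the other, as $a$ and $a'$ are twins adjacent to $x$ in $G_1$. The second case is symmetric. So there are $O(t^2\tau)$ quadruples. Delete the edge $xa$ of each to obtain $G'$.

In all we have deleted $O(t^2\tau)=o(dn)$ edges. Each edge of $G'$ has an end none of whose twins is adjacent in $G'$ to the other end. Direct the edge towards such an end.
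\end{proof}

\section{Analysis of short cycles}\label{sec:cycles}

It remains to prove Lemma~\ref{lem:key}. We treat lenses of odd length first, and then reduce the general case to them by gluing two lenses together.

Call a path $p_0\dotsm p_m$ with $2\leq m\leq\ell$ \emph{open} if none of its interior vertices is in $\Phi(p_0,p_m)$. The definition of $\Phi$ and Lemma~\ref{lem:S} give three properties of an open path.
\begin{enumerate}[label=O\arabic*.,ref=O\arabic*]
\item\label{O1} Its ends are $m$-linked. In particular $m<\ell$.
\item\label{O2} $p_0\in\Phi(p_1,p_m)$ and $p_m\in\Phi(p_0,p_{m-1})$.
\item\label{O3} If $m$ is even and $m\geq4$, then $p_0$ or $p_m$ lies in $\Phi(p_1,p_{m-1})$.
\end{enumerate}

Let $(u,u')$ be a lens of length $j$, with vertex set $C$. The \emph{span} $\spn X$ of $X\subset C$ is the smallest set $Y$ with $X\subset Y\subset C$ such that $\Phi(x,y)\cap C\subset Y$ for all distinct $x,y\in Y$. By \eqref{eq:split}, every subpath of $u$ or $u'$ lies in the span of its ends.

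Consider a listing of $C$, with repetitions allowed, in which each vertex after the first is adjacent to an earlier one. A vertex after the first is \emph{free} if it is outside the span of the earlier ones. The lens is \emph{cheap} if some such listing has at most $j-1$ free vertices. There are at most $\Delta$ choices for each free vertex and $\lesssim1$ choices for each other vertex after the first. So the number of cheap lenses is $\lesssim n\Delta^{j-1}$. By listing one of the two paths first, we see that
\begin{equation}\label{eq:star}
\parbox{0.8\textwidth}{in a lens that is not cheap, no vertex of $u$ is in the span of the vertices before it on $u$, or of those after it on $u$; likewise for~$u'$.}
\end{equation}

\begin{lemma}\label{lem:odd}
If a lens of odd length $j$ is not cheap, then $u_1,u'_1$ are twins or $u_{j-1},u'_{j-1}$ are twins.
\end{lemma}
\begin{proof}
For $0\leq a,b\leq j$ put
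\[
U(a,b)=\spn{u_0,\dotsc,u_a,u'_0,\dotsc,u'_b},\qquad D(a,b)=\spn{u_a,\dotsc,u_j,u'_b,\dotsc,u'_j}.
\]
A \emph{cell} is a pair $(a,b)$ with $1\leq a,b\leq j$. It is a \emph{$D$-cell} if $u_{a-1},u'_{b-1}\notin D(a,b)$, and a \emph{$U$-cell} if $u_a,u'_b\notin U(a-1,b-1)$. Reversing both paths exchanges the two notions and sends $(a,b)$ to $(j+1-a,j+1-b)$.

If $(a,b)$ is a $D$-cell and $a+b\leq j+1$, then the path
\[
Q(a,b)=u_au_{a-1}\dotsm u_0u'_1\dotsm u'_b
\]
is open. Indeed, its length is at most $j+1\leq\ell$. If $D(a,b)$ contained $u_i$ for some $i<a$, it would contain all of $u_i\dotsm u_a$, including $u_{a-1}$. The same goes for $u'$. So no interior vertex of $Q(a,b)$ is in $D(a,b)$, which contains $\Phi(u_a,u'_b)\cap C$.

\paragraph{Part 1 (two thresholds).} For $1\leq a\leq j$ let
\[
f(a)=\min\{b:u_a\in U(a-1,b)\},\qquad g(a)=\min\{b:u_{a-1}\notin D(a,b)\}.
\]
Both lie in $\{1,\dotsc,j\}$, by \eqref{eq:star} and because $U(a-1,j)=D(a,0)=C$. For $b=g(a)$ we have $D(a,b-1)\neq D(a,b)$, so $u'_{b-1}\notin D(a,b)$. Thus $(a,g(a))$ is a $D$-cell. Similarly $(a,f(a))$ is a $U$-cell.

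We claim that $f(a)\leq g(a)$. If $a+g(a)\leq j+1$, then \ref{O2} for $Q(a,g(a))$ gives $u_a\in U(a-1,g(a))$, as needed. If $a+f(a)\geq j+1$, the same argument for the reversed lens gives $u_{a-1}\in D(a,f(a)-1)$, so $g(a)\geq f(a)$. In the remaining case $f(a)<j+1-a<g(a)$.

Exchanging $u$ and $u'$, we define $f'(b)=\min\{a:u'_b\in U(a,b-1)\}$ and $g'(b)=\min\{a:u'_{b-1}\notin D(a,b)\}$, and obtain $f'(b)\leq g'(b)$.

\paragraph{Part 2 (the thresholds agree).} A monotone lattice path from $(0,0)$ to $(j,j)$ gives two listings of $C$. The first starts at $u_0$ and follows the path, listing $u_a$ at a step from $(a-1,b)$ to $(a,b)$, and $u'_b$ at a step from $(a,b-1)$ to $(a,b)$. The second starts at $u_j$ and follows the path backward, listing $u_{a-1}$ and $u'_{b-1}$ at these steps.

The step between $(a-1,b)$ and $(a,b)$ is free in the first listing exactly when $b<f(a)$, and in the second exactly when $b\geq g(a)$. The other steps are governed by $f'$ and $g'$ in the same way. By Part~1, no step is free in both listings. If $f(a)<g(a)$, take a lattice path that uses the step from $(a-1,f(a))$ to $(a,f(a))$. This step is free in neither listing. The two listings then have at most $2j-1$ free vertices between them, and the lens is cheap. Hence $f=g$, and likewise $f'=g'$.

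\paragraph{Part 3 (parity).} For $b=g(a)$, the cell $(a,b)$ is both a $D$-cell and a $U$-cell. The first property gives $g'(b)\leq a$ and the second gives $f'(b)\geq a$. So $g'(g(a))=a$, and $g$ is a permutation of $\{1,\dotsc,j\}$. As $j$ is odd, more than half of these numbers are odd. So there is an odd $a$ for which $b=g(a)$ is odd.

Reversing the lens if necessary, we may assume that $a+b\leq j+1$. Then $Q(a,b)$ is an open path of even length. If $a+b\geq4$, then \ref{O3} puts $u_a$ or $u'_b$ in $U(a-1,b-1)$, which is impossible in a $U$-cell. So $a=b=1$, and $u_1,u'_1$ are twins by~\ref{O1}.
\end{proof}

Let $m$ be odd, with $3\leq m<\ell$. A \emph{hook} is a path $p_0\dotsm p_m$ that satisfies \ref{O2} and whose two subpaths of length $m-1$ are rigid.

\begin{lemma}\label{lem:hooks}
The number of pairs $(p,p^*)$ of hooks of length $m$ with $p_0=p^*_0$ and $p_m=p^*_m$ is $\lesssim n\Delta^{m-1}$.
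\end{lemma}
\begin{proof}
By \ref{O2} there are $\lesssim n\Delta^{m-1}$ hooks. By Lemma~\ref{lem:rigid}, the ends of a hook and any one interior vertex determine it up to $\lesssim1$ choices. This disposes of the pairs that share an interior vertex. Any other pair forms a cycle, which we cut into two new paths of length $m$:
\[
v=p_1p_0p^*_1\dotsm p^*_{m-1},\qquad v'=p_1p_2\dotsm p_mp^*_{m-1}.
\]
Given $v$, there are $\lesssim1$ choices for $p_m\in\Phi(p_0,p^*_{m-1})$, and then for the rigid path $p_1\dotsm p_m$. Given $v'$, there are $\lesssim1$ choices for $p_0\in\Phi(p_1,p_m)$, and then for the rigid path $p^*_0\dotsm p^*_{m-1}$. So, by Lemma~\ref{lem:rigid}, there are $\lesssim n\Delta^{m-1}$ pairs for which $v$ or $v'$ is not rigid.

For the remaining pairs, $(v,v')$ is a lens of odd length. The second vertices $p_0,p_2$ are not twins, because $p_0p_1p_2$ is rigid. Neither are the penultimate vertices $p^*_{m-2},p_m$, because $p^*_{m-2}p^*_{m-1}p_m$ is rigid. By Lemma~\ref{lem:odd} the lens is cheap, and there are $\lesssim n\Delta^{m-1}$ cheap lenses.
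\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
We need only count lenses that are not cheap. In such a lens $X=\spn{u_1,\dotsc,u_j}$ does not contain $u_0$, by \eqref{eq:star}. Let $k\geq1$ be the least index with $u'_k\in X$. Then
\[
p=p_0\dotsm p_m=u_1u_0u'_1\dotsm u'_k
\]
is an open path of length $m=k+1$. As $u_1,u'_1$ are not twins, \ref{O1} gives $3\leq m<\ell$. If $m$ were even, \ref{O3} and \ref{O2} would give $p_m\in\spn{p_1,p_{m-1}}$. This says that $u'_k\in\spn{u'_0,u'_{k-1}}$, contrary to \eqref{eq:star}. So $m$ is odd.

Fix $k$. There are $\lesssim n\Delta^{k-1}$ non-rigid choices for $p_0\dotsm p_{m-1}$. Each extends to $\lesssim\Delta^{j-k}$ of our lenses: choose $p_m$ using \ref{O2}, then the rest of $u'$, and then the rigid path $u$. These lenses number $\lesssim n\Delta^{j-1}$. Let $\mathcal F$ be the family of the remaining ones. For each of them $p$ is a hook.

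Sort $\mathcal F$ into classes according to $(u_1,\dotsc,u_j,u'_k)$. Since $u'_k\in X$, there are $\lesssim n\Delta^{j-1}$ classes. Two lenses in one class give two hooks with the same ends. Conversely, a pair of hooks arises from $\lesssim\Delta^{j-k}$ such pairs of lenses. Indeed, once $u'_{k+1},\dotsc,u'_j$ are chosen for the first lens, the ends of both lenses are known, and all four paths are rigid. The Cauchy--Schwarz inequality and Lemma~\ref{lem:hooks} now give
\[
\abs{\mathcal F}^2\lesssim n\Delta^{j-1}\cdot n\Delta^{k}\cdot\Delta^{j-k}=n^2\Delta^{2j-1}.\qedhere
\]
\end{proof}

\section{Lower bound for growing \texorpdfstring{$t$}{t}}\label{sec:growing}

We apply Lemma~\ref{lem:blowup} to an unbalanced random graph. We need a standard estimate in the manner of Erd\H{o}s and Tetali \cite{ET}. Suppose that the edges of a graph appear independently, and that the expected number of paths from a given family that appear is at most $\mu$. The expected number of ordered $r$-tuples of edge-disjoint such paths is at most $\mu^r$. So, for $r<s$,
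\begin{equation}\label{eq:tail}
\Pr[\text{$s$ edge-disjoint paths of the family appear}]\leq\Bigl(\frac{\mu}{s-r}\Bigr)^r.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:growing}]
Fix a small $\eta>0$, and let $\alpha$ attain the maximum that defines $\kappa$. Take sets $A$ and $B$ of sizes $a=\lfloor\alpha n/M\rfloor$ and $b=\lfloor(1-\alpha)n\rfloor$. Define $\lambda$ and $p$ by
\[
\lambda^{\ell/2}=(1-3\eta)ta,\qquad p^2ab=\lambda.
\]
Form $H$ by joining each pair in $A\times B$ independently with probability $p$. Note that $\lambda=\Theta(n^{2/\ell})$ and $pa=\Omega(n^{1/(2\ell)})$. By Chernoff's bound, with high probability $H$ has $(1+o(1))pab$ edges and all vertices of $B$ have degree at most $2pa$.

The expected number of paths of length at most $\ell$ between two vertices of $A$ is at most $\sum_{k=1}^{\ell/2}\lambda^k/a\leq(1-2\eta)t$. Separated paths between them are edge-disjoint. By \eqref{eq:tail} with $s=t$ and $r=\lfloor\eta t\rfloor$, the probability that there are $t$ of them is at most $(1-\eta)^{r}=o(n^{-2})$.

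For $x,y\in B$, expose the edges at $x$ and $y$ first, and suppose that both degrees are at most $2pa$. Removing the end edges from separated paths between $x$ and $y$ leaves edge-disjoint paths from $N(x)$ to $N(y)$ in $H-\{x,y\}$, of lengths between $2$ and $\ell-2$. The expected number of paths of this kind is at most
\[
(2pa)^2\sum_{k=1}^{\ell/2-1}\lambda^k/a=O(\lambda^{\ell/2}/b)=O(1).
\]
By \eqref{eq:tail} with $s=\lceil t/\ell\rceil$ and $r=\lfloor s/2\rfloor$, the probability that $s$ edge-disjoint ones appear is $o(n^{-2})$.

Finally, the expected number of cycles of length at most $\ell$ is $O(\lambda^{\ell/2})=O(n)=o(pab)$. Delete an edge from each. With high probability the resulting graph $H$ satisfies the hypotheses of Lemma~\ref{lem:blowup}. Then $H(M)$ is $\Theta_{\ell,t}$-free, has at most $n$ vertices, and has
\[
(1+o(1))M\sqrt{\lambda ab}=(1+o(1))(1-3\eta)^{1/\ell}c_\ell\sqrt t\,n^{1+1/\ell}
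\]
edges. Now let $\eta\to0$.
\end{proof}

\section{Lower bound for fixed \texorpdfstring{$t$}{t}}\label{sec:fixed}

Here we use the random algebraic graphs of \cite{Conlon,BT}. Let $q$ be a large prime. Such a graph has two copies $U,V$ of $\F_q^\ell$ as its parts. Its edges are the common zeros in $U\times V$ of $\ell-1$ independent, uniformly random polynomials of degree at most $2\ell^2$ in $2\ell$ variables. We quote two facts.
\begin{enumerate}[label=A\arabic*.,ref=A\arabic*]
\item\label{A1} Any $r\leq\ell$ given pairs in $U\times V$ are all edges with probability $q^{-(\ell-1)r}$ \cite[Lemma~2]{Conlon}.
\item\label{A2} There are constants $T$ and $C$, depending only on $\ell$, such that in the multigraph formed by $\ell$ independent such graphs on $U\cup V$, the expected number of pairs joined by at least $T$ paths of length at most $\ell$ is at most $C$ \cite[Section~7, with $h=\ell$]{BT}.
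\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Put $h=\lfloor(t/(\ell T))^{2/\ell}\rfloor$, so that $1\leq h\leq M$. Let $A,B_1,\dotsc,B_h$ be disjoint copies of $\F_q^\ell$, and let $B=\bigcup_iB_i$. Form $H$ by placing an independent random algebraic graph between $A$ and each $B_i$. For a set $I$ of at most $\ell$ indices, let $H_I$ be the subgraph induced by $A$ and the $B_i$ with $i\in I$. Call a pair of vertices \emph{$I$-bad} if it is joined in $H_I$ by at least $T$ paths of length at most~$\ell$.

To count these pairs, map each $B_i$ with $i\in I$ onto one set $V$ by an independent random translation. Translations preserve the distribution of a random algebraic graph, so \ref{A2} applies to the image of $H_I$. Given an $I$-bad pair and $T$ paths joining it, the map is injective on these paths with probability at least $1/2$. A pair in the image has at most $\ell^2$ preimages. So the expected number of $I$-bad pairs is at most $2\ell^2C$.

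Delete one vertex from every pair that is $I$-bad for some $I$, and one edge from every cycle of length at most $\ell$. By \ref{A1}, the expected number of these cycles is at most $\sum_{k\leq\ell/2}(hq^2)^k$. So in expectation we lose $O_h(q^\ell)$ of the $hq^{\ell+1}$ edges. Fix an outcome in which at least $hq^{\ell+1}/2$ edges remain.

A path of length at most $\ell$ has at most $\ell/2$ interior vertices in $B$. So the paths between two given vertices lie in at most $h^{\ell/2}$ of the graphs $H_I$, and there are fewer than $Th^{\ell/2}\leq t/\ell$ of them. By Lemma~\ref{lem:blowup}, $H(h)$ is $\Theta_{\ell,t}$-free. It has at most $2hq^\ell$ vertices and at least $h^2q^{\ell+1}/2$ edges. By Bertrand's postulate, we may take $q$ between $\frac12(n/2h)^{1/\ell}$ and $(n/2h)^{1/\ell}$. The number of edges is then
\[
\Omega_\ell\bigl(h^{1-1/\ell}n^{1+1/\ell}\bigr)=\Omega_\ell\bigl(t^{2/\ell-2/\ell^2}n^{1+1/\ell}\bigr).\qedhere
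\]
\end{proof}

\end{document}
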